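\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{clm}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\bR}{\mathbb R}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Up}{\mathrm{Up}}
\newcommand{\Down}{\mathrm{Down}}
\newcommand{\etal}{\emph{et al.}}

\title{Adaptive Complexity of Testing Monotonicity\\ for Every Size of the Range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A monotonicity tester reads a few values of a function, and has to tell whether the function is monotone or $\eps$-far from monotone.
We study how the number of queries depends on the size of the range for functions $f\colon[n]^d\to[r]$.
The answer is governed by the quantity
$Q=d\log\bigl(1+\min\{n,\,r/\sqrt d\}\bigr)$.
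\begin{itemize}
\item Every adaptive two-sided tester makes $\Omega(Q/\eps)$ queries.
This holds for all $n$, $d$ and $r$, and for all $\eps$ between $2^{-\Omega(Q)}$ and a small constant.
\item For $r\ge\sqrt d$, we give a tester with $O(Q/\eps)$ queries.
\item For $r\le\sqrt d$, where $Q=\Theta(r\sqrt d)$, we give a tester with $O\bigl(\frac Q\eps\log\frac2\eps\bigr)$ queries, provided that $n=2$ or $r\ge\log^5(2d/\eps)$.
\end{itemize}
Thus, for small constant $\eps$, the complexity is $\Theta(Q)$ on the hypercube for every $r$, and on every hypergrid for every $r\ge\log^5 d$.
In the remaining case, our bounds differ by a factor of $O(\log^5 d)$.
\end{abstract}

\section{Introduction}

The \emph{hypergrid} $[n]^d$ is ordered coordinatewise.
It is called the \emph{line} when $d=1$, and the \emph{hypercube} when $n=2$.
A function $f\colon[n]^d\to[r]$ is \emph{monotone} if $f(x)\le f(y)$ whenever $x\le y$.
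It is \emph{$\eps$-far from monotone} if at least an $\eps$ fraction of its values must be changed to make it monotone.
An \emph{$\eps$-tester} is a randomised algorithm that queries $f$, and, with probability at least $2/3$, accepts if $f$ is monotone and rejects if $f$ is $\eps$-far from monotone.
The tester is \emph{1-sided} if it never rejects a monotone function, and \emph{non-adaptive} if it fixes all its queries in advance.
Unless we say otherwise, testers may be adaptive and 2-sided.

The problem goes back to Erg\"un \etal~\cite{EKKRV} for the line and to Goldreich \etal~\cite{GGLRS} for the hypercube.
Most of the work on it concerns two extreme cases.
Boolean functions can be tested with roughly $\sqrt d$ queries, whereas functions with unrestricted range need $d\log n$ of them.
This paper determines what happens in between.

\paragraph{Prior work.}
We begin with the upper bounds.
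Chakrabarty and Seshadhri~\cite{CS13} gave a tester with $O(\eps^{-1}d\log n)$ queries for any range.
For Boolean functions, Khot, Minzer and Safra~\cite{KMS} achieved $\widetilde O(\sqrt d/\eps^2)$ on the hypercube, and Black, Chakrabarty and Seshadhri~\cite{BCS23b} achieved $d^{1/2+o(1)}/\eps^2$ on hypergrids.
For general $r$, Pallavoor, Raskhodnikova and Varma~\cite{PRV} obtained $O(\eps^{-1}\log r)$ on the line and $O(\frac d\eps\log\frac d\eps\log r)$ on hypergrids.
Black, Kalemaj and Raskhodnikova~\cite{BKR} obtained $\widetilde O(r\sqrt d/\eps^2)$ on the hypercube.

We state the lower bounds for constant $\eps$.
The bound $\Omega(d\log n)$ is due to Fischer~\cite{Fis} for the line and to Chakrabarty and Seshadhri~\cite{CS14} in general.
Both proofs use Ramsey theory, and need an enormous range.
Belovs~\cite{Bel} replaced this by an explicit construction, which gives $\Omega(\min\{d\log n,\ \log r/\log\log r\})$.
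Blais, Brody and Matulef~\cite{BBM} proved $\Omega(\min\{d,r^2\})$ using communication complexity.
For Boolean functions, the papers~\cite{BB,CWX,CCCPS} led to $\Omega(d^{1/2-\delta})$ for every $\delta>0$, with $\eps$ depending on $\delta$.

More was known for restricted testers.
Non-adaptive testers need $\Omega(d\log n)$ queries when $r=nd$~\cite{BRY}.
Non-adaptive 1-sided testers need $\Omega(\min\{r\sqrt d,d\})$ queries~\cite{BKR}.
The latter paper asks whether adaptivity helps when the range is small.

\paragraph{Our results.}
For integers $n,r\ge2$ and $d\ge1$, let
\[
Q=d\log\Bigl(1+\min\Bigl\{n,\frac r{\sqrt d}\Bigr\}\Bigr)=
\begin{cases}
\Theta(r\sqrt d),&\text{if $r\le\sqrt d$;}\\
d\log(1+r/\sqrt d),&\text{if $\sqrt d\le r\le n\sqrt d$;}\\
\Theta(d\log n),&\text{if $r\ge n\sqrt d$.}
\end{cases}
\]
Our main result is the following lower bound.

\begin{thm}\label{thm:main}
There is a constant $c>0$ such that, if $2^{-cQ}\le\eps\le c$, every $\eps$-tester for monotonicity of $f\colon[n]^d\to[r]$ makes $\Omega(Q/\eps)$ queries.
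\end{thm}

We complement it with two testers.
Both are adaptive and 1-sided, and both work for any real-valued function on $[n]^d$ that takes at most $r$ distinct values.

\begin{thm}\label{thm:large}
If $r\ge\sqrt d$, monotonicity can be $\eps$-tested with $O(Q/\eps)$ queries.
\end{thm}

\begin{thm}\label{thm:small}
If $r\le\sqrt d$, monotonicity can be $\eps$-tested with
\[
O\Bigl(\bigl(r+\log^5(2d/\eps)\bigr)\frac{\sqrt d}{\eps}\log\frac2\eps\Bigr)
\]
queries.
If $n=2$, the term $\log^5(2d/\eps)$ can be omitted.
\end{thm}

\begin{cor}
Fix $\eps\le c$.
If $n=2$ or $r\ge\log^5d$, the query complexity of $\eps$-testing monotonicity of $f\colon[n]^d\to[r]$ is $\Theta(Q)$.
Otherwise, it is $\Omega(Q)$ and $O(Q\log^5d)$.
\end{cor}

(If $Q$ is too small for Theorem~\ref{thm:main} to apply, then it is bounded by a function of $\eps$, and the lower bound is trivial.)

So the complexity grows linearly in $r$ up to $r=\sqrt d$, then logarithmically, and stops growing at $r=n\sqrt d$.
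On the hypercube, it is $\Theta(\min\{r\sqrt d,d\})$.
This answers the question from~\cite{BKR}: for constant $\eps$, adaptivity saves at most a polylogarithmic factor, whatever the range.
For example, at $r=d^{1/4}$ the complexity is $\Theta(d^{3/4})$, while the previous adaptive lower bound was $\Omega(\sqrt d)$.
The extreme cases $r=2$ and $d=1$ of Theorem~\ref{thm:main} give $\Omega(\sqrt d)$ and $\Omega(\log\min\{n,r\})$, which sharpen~\cite{CCCPS} and~\cite{Bel}.

Our bounds are not tight everywhere.
There is a polylogarithmic gap when $n>2$ and $r<\log^5(2d/\eps)$.
There is a gap of $\log(1/\eps)$ when $r<\sqrt d$.
Finally, Theorem~\ref{thm:main} says nothing about $\eps<2^{-cQ}$.

The lower bound is a reduction from set disjointness, built on the parity gadget of~\cite{BBM}.
For large $r$, in Section~\ref{sec:lowerLarge}, we put copies of the gadget into a hierarchy of random cells like that of~\cite{Bel}.
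A query then learns something new on one level only.
For small $r$, in Section~\ref{sec:lowerSmall}, we use a variant of Talagrand's random DNF~\cite{Tal}, which also underlies~\cite{BB,CWX,CCCPS}.
We replace each term by a threshold condition far in the tail.
Unlike a threshold near the middle, such a condition has a constant fraction of its measure on its boundary.
As a result, the gadget stays far from monotone even when it is rounded to two values.
The two testers are in Sections~\ref{sec:upperLarge} and~\ref{sec:upperSmall}.

\section{Preliminaries}

We write $[n]=\{0,1,\dots,n-1\}$, and take logarithms in base 2.
The Hamming weight of $y$ is $|y|$.
The \emph{measure} of a subset of the domain is the fraction of the points it contains.
We denote by $\dist(f)$ the least measure of a set on which $f$ has to be changed to become monotone.

A pair $x<y$ is \emph{violated} if $f(x)>f(y)$.
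Given disjoint violated pairs, $\dist(f)$ is at least the measure of the set of their lower endpoints.
Conversely, if a set contains no violated pair, then the restriction of $f$ to it extends to a monotone function that only uses values of $f$.

Our testers only compare values.
Hence, in their analysis, we may replace the values by their ranks and assume that they lie in $[r]$.
The testers reject only on seeing a violated pair, so they are 1-sided.

We use four known results.

\begin{thm}[\cite{KS,Raz}]\label{thm:disj}
Suppose Alice holds $A\subseteq U$ and Bob holds $B\subseteq U$.
Deciding whether $A\cap B=\emptyset$ with bounded error takes $\Omega(|U|)$ bits of communication, even with shared randomness.
\end{thm}

\begin{thm}[\cite{CDJS}]\label{thm:dimred}
If $\ell$ is a uniformly random axis-parallel line in $[n]^d$, then $\E\dist(f|_\ell)\ge\dist(f)/(4d)$ for every $f\colon[n]^d\to\bR$.
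\end{thm}

\begin{thm}[\cite{KMS,PRW}]\label{thm:KMS}
Let $f\colon\{0,1\}^d\to\{0,1\}$.
Assign each violated edge of the hypercube to one of its endpoints, in any way, and let $\deg(x)$ be the number of edges assigned to $x$.
Then $\E_x\sqrt{\deg(x)}=\Omega(\dist(f))$.
\end{thm}

\begin{thm}[\cite{BKR}]\label{thm:decomp}
Let $f$ be a real-valued function on the vertices of a directed acyclic graph, ordered by reachability.
There are Boolean functions $f_1,f_2,\dots$ on the same graph and disjoint sets of vertices $H_1,H_2,\dots$ with the following properties.
Every edge violated by $f_i$ is violated by $f$ and has both ends in $H_i$, and $\sum_i\dist(f_i)\ge\dist(f)/2$.
\end{thm}

Our reductions follow the scheme of~\cite{BBM}.

\begin{lem}\label{lem:reduction}
Suppose each pair $A,B\subseteq U$ defines a distribution on functions $f\colon[n]^d\to[r]$ such that
\begin{enumerate}
\item[(i)] if $A\cap B=\emptyset$, then $f$ is always monotone;
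\item[(ii)] otherwise, $f$ is $\eps$-far from monotone with probability $\Omega(1)$;
\item[(iii)] using shared randomness, Alice and Bob can answer adaptive queries to a sample $f$ by exchanging two bits per query.
\end{enumerate}
Then every $\eps$-tester makes $\Omega(|U|)$ queries.
\end{lem}

\begin{proof}
Let $\rho=\Omega(1)$ be the bound in (ii).
Reduce the error of the tester to $\rho/4$ by $O(1)$ repetitions, and let the players run it on $f$.
It rejects with probability at most $\rho/4$ if the sets are disjoint, and at least $3\rho/4$ otherwise.
So $O(1)$ independent runs decide disjointness, and Theorem~\ref{thm:disj} applies.
\end{proof}

We also use the gadget of~\cite{BBM}, in the following form.
It is specified by two sets of indices $A,B$ and two \emph{masks} $a,b\in\{0,1\}$, and it maps a binary string $y$ to
\begin{equation}\label{eqn:gadget}
g(y)=3|y|+2\alpha(y)+2\beta(y),
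\qquad\text{where}\quad
\alpha(y)=a\oplus\bigoplus_{i\in A}y_i,\quad
\beta(y)=b\oplus\bigoplus_{i\in B}y_i .
\end{equation}
Suppose we change $y_i$ from 0 to 1.
If $i\notin A\cap B$, then $g$ increases by at least 1.
If $i\in A\cap B$ and $\alpha=\beta=1$ before the change, then $g$ decreases by 1.

\section{Proof of Theorem~\ref{thm:main} for Large Range}\label{sec:lowerLarge}

In this section, we assume $n\ge4$ and $r\ge405\sqrt d$.
Let $k\ge2$ be the largest integer with $2^k\le n$ and $5\cdot9^k\sqrt d\le r$.
Then $kd=\Theta(Q)$.
Let $m=\lfloor1/(32\eps)\rfloor$.
If $c$ is small enough, then $1\le m\le(3/2)^{kd/2}$.
The universe of the disjointness problem is
\[
U=\bigl\{(\tau,j,i) : \tau\in[m],\ k/2\le j<k,\ i\in[d]\bigr\},
\qquad\text{so that }|U|=\Omega(Q/\eps).
\]

Halve $[n]$ repeatedly $k$ times, splitting an interval of size $s$ into a left part of size $\lceil s/2\rceil$ and a right part of size $\lfloor s/2\rfloor$.
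Since $2^k\le n$, each part has between $1/3$ and $2/3$ of the elements.
For $v\in[n]$ and $j\in[k]$, let $\eta_j(v)$ be 0 or 1 according to whether $v$ goes left or right on step $j$.
For $x\in[n]^d$, let $y_j(x)=(\eta_j(x_i))_{i\in[d]}$.
The \emph{cell} of $x$ on level $j$ is the set of points with the same $y_0,\dots,y_{j-1}$ as $x$.
Its measure is at most $(2/3)^{jd}$.

Each cell on each level $j\in[k]$ independently receives a uniformly random \emph{label} $\tau\in[m]$ and two uniformly random masks.
Its gadget~\eqref{eqn:gadget} uses these masks and the sets $\{i:(\tau,j,i)\in A\}$ and $\{i:(\tau,j,i)\in B\}$.
Let $g_j(x)$ be the value on $y_j(x)$ of the gadget of the level-$j$ cell of $x$, and define
\[
F(x)=\sum_{j\in[k]}9^{k-1-j}g_j(x).
\]

We now truncate $F$.
Let $L(x)=3\sum_j9^{k-1-j}|y_j(x)|$.
Then $0\le F-L\le9^k/2$.
Moreover, $L$ is a sum of $d$ terms, each depending on one coordinate and lying in $[0,\frac38 9^k]$.
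Call $x$ \emph{typical} if $|L(x)-\E L|\le9^k\sqrt d$.
By Chebyshev's inequality, the atypical points have measure less than $1/12$.
At a typical point, and at any point that differs from it in one coordinate, $|F-\E L|\le2\cdot9^k\sqrt d$.
Choose $r$ consecutive integers that include all the integers in this window.
The function $f$ is obtained by clamping $F$ to these integers and shifting them to $[r]$.

\begin{clm}\label{clm:order}
Let $x<x'$ differ only in coordinate $i$, and let $j$ be the first level on which $\eta_j(x_i)\ne\eta_j(x'_i)$.
Then $g_j(x')-g_j(x)$ is non-zero, and $F(x')-F(x)$ has the same sign.
\end{clm}

\begin{proof}
We have $g_l(x)=g_l(x')$ for $l<j$.
On level $j$, both points use the same gadget, and the weights of its inputs differ by 1.
Hence, $g_j(x')-g_j(x)$ is odd.
For $l>j$, the gadgets may differ, but the weights of their inputs still differ by at most 1.
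Hence, $|g_l(x')-g_l(x)|\le7$.
Finally, $\sum_{l>j}7\cdot9^{k-1-l}<9^{k-1-j}$.
\end{proof}

In Claim~\ref{clm:order}, the $i$-th bit of $y_j$ goes from 0 to 1.
If there is no such level $j$, then $F(x)=F(x')$.
Thus, $f$ is monotone when $A\cap B=\emptyset$, which is condition (i) of Lemma~\ref{lem:reduction}.
The next two claims give (ii) and (iii).

\begin{clm}
If $A\cap B\ne\emptyset$, then $f$ is $\eps$-far from monotone with probability at least $1/68$.
\end{clm}

\begin{proof}
Let $(\tau,j,i)\in A\cap B$.
In each interval that is split on step $j$, match the elements of the right part with distinct elements of the left part.
Applying this matching to coordinate $i$ gives disjoint pairs $x<x'$ whose lower endpoints have measure at least $1/3$.
Keep the pairs with typical $x$.
Their lower endpoints have measure at least $1/4$.

Call such a pair \emph{active} if its level-$j$ cell has label $\tau$, and the gadget of this cell has $\alpha=\beta=1$ on $y_j(x)$.
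This happens with probability $1/(4m)$.
By Claim~\ref{clm:order} and the choice of the window, active pairs are violated by $f$.

Let $X$ be the measure of the lower endpoints of the active pairs.
Then $\E X\ge1/(16m)$.
The contributions of different cells to $X$ are independent, and each is at most $(2/3)^{jd}\le1/m$.
Hence, $\E X^2\le(\E X)^2+\E X/m\le17(\E X)^2$.
By the Paley--Zygmund inequality, $X\ge1/(32m)\ge\eps$ with probability at least $1/68$.
\end{proof}

\begin{clm}
Alice and Bob can answer each query by exchanging two bits.
\end{clm}

\begin{proof}
The labels are taken from the shared randomness, and the masks are chosen when they are first needed.
To answer a query $x$, both players have to learn the bits $\alpha$ and $\beta$ on every level $j$.
There are three cases.

If no earlier query lies in the level-$j$ cell of $x$, the two bits are uniform and independent of the past.
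The players take them from the shared randomness.
This determines the mask $a$ of the cell for Alice, and the mask $b$ for Bob.
If an earlier query has the same $y_0,\dots,y_j$ as $x$, the two bits are already known.
In the remaining case, Alice announces $\alpha$ and Bob announces $\beta$.
This case occurs for at most one $j$, because the cells are nested.
\end{proof}

By Lemma~\ref{lem:reduction}, the tester makes $\Omega(|U|)=\Omega(Q/\eps)$ queries.

\section{The Case of Small Range}\label{sec:lowerSmall}

It remains to prove Theorem~\ref{thm:main} when $n<4$ or $r<405\sqrt d$.
In this case, $Q=\Theta(\min\{r\sqrt d,d\})$.
We now let
\[
k=\bigl\lfloor\min\{r\sqrt d,d\}/100\bigr\rfloor .
\]
The condition $2^{-cQ}\le c$ with a small $c$ lets us assume that $k$ and $d$ exceed any fixed constant.

The function will depend on $x$ only through $z=y_0(x)\in\{0,1\}^d$, and we treat it as a function of $z$.
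The bits of $z$ are independent, and equal 1 with probability $p=\lfloor n/2\rfloor/n\in[1/3,1/2]$.
Measures of sets of strings $z$ refer to this distribution.
Let $s_0=\lceil pd\rceil$.
Call $s$, and any $z$ with $|z|=s$, \emph{central} if $s_0\le s\le s_0+\sqrt d$.
By the Berry--Esseen theorem, the central strings have measure $\Omega(1)$.

If $|z|=s$, then $k$ distinct random coordinates of $z$ contain exactly $w$ ones with probability
$\pi_s(w)=\binom sw\binom{d-s}{k-w}/\binom dk$.
Let $t=\lceil3k/4\rceil$ and $N=\lfloor1/\pi_{s_0}(t)\rfloor$.

\begin{clm}\label{clm:tail}
We have $N\ge2^{k/25}$.
For each central $s$, there is an integer $w=w(s)$ with $t\le w\le t+r-2$ such that
\[
\frac1{5N}\le\pi_s(w)\le\frac2N
\qquad\text{and}\qquad
\sum_{v\ge w-1}\pi_s(v)\le\frac{24}N .
\]
\end{clm}

\begin{proof}
A central $s$ satisfies $d/3\le s\le0.51d$, and $k\le d/100$.
Therefore, the ratio
\[
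\frac{\pi_s(v+1)}{\pi_s(v)}=\frac{k-v}{v+1}\cdot\frac{s-v}{d-s-k+v+1}
\]
is at most $1/2$ for $0.7k\le v<k$, and at least $1/10$ for $0.7k\le v\le0.8k$.
The upper bound gives $\pi_{s_0}(t)\le2^{-(t-\lceil0.7k\rceil)}$, and so $N\ge2^{k/25}$.
Next,
\[
\frac{\pi_{s+1}(t)}{\pi_s(t)}=\frac{(s+1)(d-s-k+t)}{(s+1-t)(d-s)} .
\]
This is at least 1 because $t(d+1)\ge k(s+1)$, and at most $\frac{s+1}{s+1-t}\le2^{6k/d}$.
Hence, $1/2\le N\pi_s(t)\le2^{6k/\sqrt d}$ for central $s$.

Let $w$ be the least integer $w\ge t$ with $N\pi_s(w)\le2$.
Then $w-t\le6k/\sqrt d\le0.06r<r-1$.
Also, $w\le0.8k$, as $d$ is large.
Either $w=t$ or $N\pi_s(w-1)>2$, and in both cases $N\pi_s(w)\ge1/5$.
The last sum in the claim is at most $10\pi_s(w)+2\pi_s(w)\le24/N$.
\end{proof}

Let $1\le m\le N$ be an integer to be chosen later, and let $U=[m]\times[k]$.
For each $u\in[N]$, independently choose a uniformly random sequence $S_u$ of $k$ distinct coordinates, and two uniformly random masks.
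Let $z_u\in\{0,1\}^k$ be the restriction of $z$ to $S_u$.
Let $g_u$ be the gadget~\eqref{eqn:gadget} with these masks and the sets $\{i:(u\bmod m,i)\in A\}$ and $\{i:(u\bmod m,i)\in B\}$.
Let $w_2(z)$ be the second largest of the numbers $|z_0|,\dots,|z_{N-1}|$, counted with multiplicity.
Define
\[
F(z)=\max\Bigl\{\max_u g_u(z_u),\ 3w_2(z)+4\Bigr\},
\qquad
f(z)=\#\bigl\{v: t\le v\le t+r-2,\ F(z)\ge3v+1\bigr\}.
\]
The values of $f$ lie in $[r]$.

If $A\cap B=\emptyset$, then every $g_u$ is monotone.
The function $w_2$ is monotone as well, hence, so is $f$.
This is condition (i) of Lemma~\ref{lem:reduction}.

For (iii), take all the random choices from the shared randomness.
If $|z_u|\le w_2(z)$, then $g_u(z_u)\le3w_2(z)+4$.
So at most one gadget affects $F(z)$, and both players know which one it is.
They announce its bits $\alpha$ and $\beta$.

\begin{clm}\label{clm:far}
There is an absolute constant $\rho>0$ such that, if $A\cap B\ne\emptyset$, then $\dist(f)\ge\rho/(2m)$ with probability at least $\rho/8$.
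\end{clm}

\begin{proof}
Let $(\tau,i)\in A\cap B$.
Take a central $z$, and let $w=w(|z|)$.
We say that $u\equiv\tau\pmod m$ \emph{marks} $z$ if
\begin{itemize}
\item $|z_u|=w$, and the $i$-th bit of $z_u$ is 1;
\item the gadget $g_u$ has $\alpha=\beta=0$ on $z_u$;
\item $|z_{u'}|\le w-2$ for all $u'\ne u$.
\end{itemize}
In this case, let $z^-$ be obtained from $z$ by setting the $i$-th coordinate of the sequence $S_u$ to 0.
Then $F(z)=3w$ and $F(z^-)=3w+1$, so $f(z^-)>f(z)$.
At both $z$ and $z^-$, the index $u$ is the only one of maximal weight.
Thus, each endpoint determines the edge, and these violated edges are disjoint.

Since $p\le1/2$, each such edge gives disjoint violated pairs in $[n]^d$ that cover all the points $x$ with $y_0(x)=z$.
Hence, $\dist(f)\ge X$, where $X$ is the measure of the marked strings.

The number of $u\equiv\tau\pmod m$ is between $N/(2m)$ and $2N/m$.
By Claim~\ref{clm:tail}, a given such $u$ marks a given central $z$ with probability at least
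\[
\frac1{5N}\cdot\frac34\cdot\frac14\cdot\Bigl(1-\frac{24}N\Bigr)^{N-1}=\Omega\Bigl(\frac1N\Bigr).
\]
These events are disjoint for different $u$.
So $\E X\ge\rho/m$ for an absolute constant $\rho>0$.

On the other hand, for any fixed $S_u$, the central $z$ with $|z_u|=w(|z|)$ have measure
$\sum_s\Pr[|z|=s]\,\pi_s(w(s))\le2/N$, where $s$ ranges over the central values.
So $X\le4/m$ always, and the claim follows.
\end{proof}

Take $m=\lfloor\rho/(2\eps)\rfloor$.
If $c$ is small enough, then $1\le m\le2^{cQ}\le N$.
Claim~\ref{clm:far} gives condition (ii), and Lemma~\ref{lem:reduction} gives the lower bound $\Omega(mk)=\Omega(Q/\eps)$.
This completes the proof of Theorem~\ref{thm:main}.

\section{Proof of Theorem~\ref{thm:large}}\label{sec:upperLarge}

The idea is that the values of a monotone function on a typical line spread over only $O(r/\sqrt d)$ integers.
To exploit this, we use the binary search of Erg\"un \etal~\cite{EKKRV} and stop it early, in the spirit of~\cite{PRV}.
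For a function $g\colon[n]\to[r]$, put $g(-1)=-\infty$ and $g(n)=+\infty$.
The \emph{search} for a point $a\in[n]$ is as follows.

\[
\fbox{\parbox{.9\textwidth}{
\begin{enumerate}
\item Query $g(a)$, and set $(u,v)\gets(-1,n)$.
\item While $g(u)\ne g(v)$:
\begin{enumerate}
\item Query $g$ at the \emph{pivot} $w=\lfloor(u+v)/2\rfloor$.
\item If the points queried in this search contain a violated pair, fail.
\item If $w=a$, pass. If $w<a$, set $u\gets w$. If $w>a$, set $v\gets w$.
\end{enumerate}
\item Pass.
\end{enumerate}
}}
\]

\begin{lem}\label{lem:search}
For any $g$, the search for a uniformly random $a$ fails with probability at least $\dist(g)$.
Its expected number of queries is $H(g)+O(1)$, where $H(g)$ is the entropy of $g(a)$.
\end{lem}

\begin{proof}
Suppose the searches for $a<b$ both pass.
Either they share a pivot $w$ with $a\le w\le b$, or they stop on the same interval, with $g(u)=g(v)$.
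In both cases, $g(a)\le g(b)$.
This proves the first statement.

Call a pivot \emph{sound} if the pivots leading to it, together with itself, contain no violated pair.
Two sound pivots $w<w'$ have a common ancestor $w''$, possibly one of them, with $w\le w''\le w'$.
So $g$ is monotone on the sound pivots.

Consider the searches that continue after $j$ pivots and have $g(a)=h$.
Their intervals satisfy $g(u)\le h\le g(v)$ and $g(u)<g(v)$.
There are at most two such intervals, since the middle one of three would have $g(u)=g(v)=h$.
Each contains at most $n/2^j$ interior points.
Writing $p_h=\Pr[g(a)=h]$, the expected number of pivots is therefore at most
\[
\sum_h\sum_{j\ge0}\min\{p_h,2^{1-j}\}\le\sum_hp_h\bigl(\log(1/p_h)+O(1)\bigr).\qedhere
\]
\end{proof}

A \emph{random axis pair} consists of a uniformly random $x$, and the point $x'$ obtained by resampling a uniformly random coordinate $i$ of $x$.

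\begin{lem}\label{lem:entropy}
If a random axis pair is violated with probability at most $1/\sqrt d$, then a random axis-parallel line $\ell$ satisfies $\E H(f|_\ell)=O(Q/d)$.
\end{lem}

\begin{proof}
Let $\Delta=(f(x)-f(x'))\operatorname{sgn}(x_i-x'_i)$, and let $\phi(a)=\E_{b\in[n]}\operatorname{sgn}(a-b)$.
The function $\phi$ has mean zero and is bounded by 1.
Hence,
\[
\E\Delta=\frac2d\E\Bigl[f(x)\sum_{j\in[d]}\phi(x_j)\Bigr]\le\frac{2r}{\sqrt d},
\qquad\text{and}\qquad
\E|\Delta|\le\E\Delta+2r\Pr[\Delta<0]\le\frac{4r}{\sqrt d}.
\]
For $g=f|_\ell$, let $\sigma=\E_{a,b}|g(a)-g(b)|$.
There is an integer $h_0$ with $\E_a|g(a)-h_0|\le\sigma$.
The numbers $\frac13(1+|h-h_0|)^{-2}$ sum to at most 1 over the integers $h$.
By the inequalities of Gibbs and Jensen, $H(g)\le2\log(1+\sigma)+2$.
Since $\E_\ell\sigma=\E|\Delta|$, we get $\E H(f|_\ell)\le2\log(1+4r/\sqrt d)+2$.
Also, $H(g)\le\log n$.
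For $r\ge\sqrt d$, the smaller of these two bounds is $O(Q/d)$.
\end{proof}

The tester first queries $O(\sqrt d)$ random axis pairs, and rejects if one is violated.
Then it runs $O(d/\eps)$ searches for random points on random lines, and rejects if one fails.
It stops and accepts if the number of queries exceeds a large constant multiple of $Q/\eps$.

Let $f$ be $\eps$-far from monotone.
If the hypothesis of Lemma~\ref{lem:entropy} is false, the first stage rejects with probability at least $2/3$.
Otherwise, the searches make $O(Q/\eps)$ queries in expectation, so the limit is exceeded with probability at most $1/6$.
By Theorem~\ref{thm:dimred} and Lemma~\ref{lem:search}, each search fails with probability at least $\eps/(4d)$.
So some search fails with probability at least $5/6$.
This proves Theorem~\ref{thm:large}.

\section{Proof of Theorem~\ref{thm:small}}\label{sec:upperSmall}

The proof has three steps.
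We shrink the grid, transfer Theorem~\ref{thm:KMS} to it, and then give the tester.

Domain reduction for Boolean functions is due to~\cite{BCS20}.
We need it for $r$ values, and our proof uses diagonals as in~\cite{HY}.
Take independent uniform $\theta_{i,a}\in[0,1)$ for $i\in[d]$ and $a\in[k]$, and define $F\colon[k]^d\to[r]$ by
\[
F(z)=f(x),\qquad\text{where }x_i=\lfloor n(z_i+\theta_{i,z_i})/k\rfloor .
\]
A violated pair of $F$ gives a violated pair of $f$.

\begin{lem}\label{lem:domain}
We have $\dist(f)\le3\E\dist(F)+rd/k$.
\end{lem}

\begin{proof}
Let $\delta=\E\dist(F)$, and let $g\colon[k]^d\to[r]$ be a monotone function closest to $F$.
Take an independent uniform $\xi\in[0,1)^d$, and let $x=\lfloor n\xi\rfloor$ and $z=\lfloor k\xi\rfloor$.
Define $z^+$ by $z^+_i=\min\{z_i+1,k-1\}$.
When $F$ and $n\xi-x$ are fixed, $x$ is uniform and $g(z^+)$ is a monotone function of $x$.
Hence, $\dist(f)\le\Pr[f(x)\ne g(z^+)]$.

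Let $\mathcal E$ be the event that all $z_i<k-1$.
It fails with probability at most $d/k$.
On $\mathcal E$, the values $F(z)$ and $F(z^+)$ use different variables $\theta_{i,a}$.
So, given $z$, the pair $(f(x),F(z^+))$ is distributed as $(F(z),F(z^+))$.
Therefore,
\[
\dist(f)\le\frac dk+\delta+\Pr[\mathcal E,\ F(z)\ne F(z^+)]
\le\frac dk+3\delta+\Pr[\mathcal E,\ g(z)\ne g(z^+)].
\]
The grid splits into at most $dk^{d-1}$ diagonals, and $g$ changes at most $r-1$ times along each.
So the last probability is at most $(r-1)d/k$.
\end{proof}

From now on, $k=2^\kappa$ is the least power of two with $k\ge4rd/\eps$.
Then $\kappa=O(\log(2d/\eps))$, and $\E\dist(F)\ge\eps/4$ if $f$ is $\eps$-far from monotone.
If $n=2$, we take $F=f$, $k=2$ and $\kappa=1$ instead.

For $s=1,\dots,\kappa$, let $h_s=k/2^s$.
An \emph{edge of scale $s$} is a pair of points of $[k]^d$ that differ in one coordinate, and by exactly $h_s$.
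Its \emph{weight} is $s^4$.

\begin{lem}\label{lem:iso}
Let $F\colon[k]^d\to\bR$.
Assign each violated edge to one of its endpoints, in any way, and let $D(x)$ be the total weight of the edges assigned to $x$.
Then $\E_x\sqrt{D(x)}=\Omega(\dist(F))$.
\end{lem}

A different extension of Theorem~\ref{thm:KMS} to hypergrids, which loses a factor of $\log k$, is proved in~\cite{BCS23a}.
We use the sorting argument of~\cite{GGLRS,DGLRRS}, but run a sorting network in all directions at once.

A \emph{layer} is a matching on $[k]$.
It acts on a binary sequence $(v_a)_{a\in[k]}$ by sorting each matched pair.
A \emph{system} is a set of conditions of the form $v_a\le v_b$.

\begin{clm}\label{clm:network}
There are layers $M_1,\dots,M_L$ and systems $P_0,\dots,P_L$ such that $P_0$ is empty, $P_L$ says that the sequence is sorted, and $M_l$ maps solutions of $P_{l-1}$ to solutions of $P_l$.
All the pairs in a layer have the same length $h_s$, and there are $s$ layers of length $h_s$.
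\end{clm}

\begin{proof}
We use Batcher's odd-even mergesort~\cite{Bat}.
For $b=1,2,4,\dots,k/2$, split $[k]$ into consecutive blocks of length $2b$, and number the positions in each block from 0.
For $h=b,b/2,\dots,1$, there is a layer consisting of pairs $(a,a+h)$ inside the blocks.
If $h=b$, we take all $a<b$.
If $h<b$, we take those $a$ for which $\lfloor a/h\rfloor$ is odd.
The length $h_s$ occurs for $s$ values of $b$.

Write a block, row by row, as a table with $h$ columns.
The invariant after the layer $(b,h)$ is that, in every block, each column is sorted, and the numbers $q_0,\dots,q_{h-1}$ of zeroes in the columns satisfy
\[
q_0\ge q_1\ge\dots\ge q_{h-1}\ge q_0-2 .
\]
This is a system.
Indeed, for sorted columns, $q_i\ge q_j-e$ says that each entry of column $i$ is at most the entry of column $j$ that is $e$ rows later, if there is one.
For $h=1$, the invariant says that the block is sorted.

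Before the layer $(b,b)$, the table has two sorted rows, so the invariant holds after it.
Now assume the invariant for $2h$.
The new column $i$ interleaves the old columns $i$ and $i+h$, and $0\le q_i-q_{i+h}\le2$.
If this difference is 0 or 1, the new column is sorted.
If it is 2, the only inversion is between an odd row and the next one, and the layer removes it.
The new counts $q_i+q_{i+h}$ are non-increasing, and their total drop is $(q_0-q_{h-1})+(q_h-q_{2h-1})\le q_0-q_{2h-1}\le2$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:iso}]
First, let $F$ be Boolean.
Let $T_l$ be the operator that applies $M_l$ to all the lines in the first direction, then to all the lines in the second direction, and so on.

Applying a layer in one direction replaces some pairs of parallel lines of any other direction by their pointwise minimum and maximum.
The solutions of a system are closed under both operations.
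So, if all the lines in one direction satisfy a system, they still do after a layer is applied in another direction.
By induction on $l$, all the lines of $T_l\cdots T_1F$, in all directions, satisfy $P_l$.
In particular, $T_L\cdots T_1F$ is monotone.

Let $\|\cdot\|$ denote the $L_1$-norm with respect to the uniform distribution.
Each $T_l$ is non-expanding in this norm, so
\[
\|T_l\cdots T_1F-F\|\le\|T_{l-1}\cdots T_1F-F\|+\|T_lF-F\| .
\]
Hence, $\dist(F)\le\sum_l\|T_lF-F\|$.

The pairs of $M_l$, taken in all directions, partition $[k]^d$ into hypercubes.
Each is a product of matched pairs and unmatched singletons.
Let $G$ be a closest function to $F$ that is monotone on each of these hypercubes.
Then $T_lG=G$, so $\|T_lF-F\|\le2\|F-G\|$.
If $M_l$ has length $h_s$, Theorem~\ref{thm:KMS}, applied to each hypercube, gives $\|F-G\|=O\bigl(\E\sqrt{\deg_s(x)}\bigr)$.
Here $\deg_s(x)$ is the number of violated edges of scale $s$ assigned to $x$.
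By the Cauchy--Schwarz inequality,
\[
\dist(F)=O\Bigl(\E\sum_s s\sqrt{\deg_s(x)}\Bigr)
=O\Bigl(\E\Bigl(\sum_s s^4\deg_s(x)\Bigr)^{1/2}\Bigr)=O\bigl(\E\sqrt{D(x)}\bigr).
\]

For general $F$, apply Theorem~\ref{thm:decomp} to the graph formed by the edges of all scales.
Use the Boolean case for each $f_i$, with the assignment inherited from $F$.
Since the sets $H_i$ are disjoint, the resulting inequalities can be added.
\end{proof}

We now describe the tester.
It compares a point with random points above and below it, as in~\cite{KMS,BKR}.
Unlike there, it adapts the length and the number of the steps to the point.
(Adaptivity was used in a different way in~\cite{CS19}.)
Let
\[
W=\sum_{s=1}^\kappa s^4\le\kappa^5,\qquad R=\max\{r,W\},\qquad I=4R\sqrt d,\qquad p_j=2^{-j}/I .
\]
We prove the bound $O\bigl(\frac I\eps\log\frac2\eps\bigr)$, which implies Theorem~\ref{thm:small}.

The random point $\Up_j(x)$ is defined as follows.
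Each coordinate independently chooses scale $s$ with probability $p_js^4$, and no scale with the remaining probability $1-p_jW\ge3/4$.
A coordinate that chose $s$ is increased by $h_s$, unless this takes it out of $[k]$.
The point $\Down_j(x)$ is defined symmetrically.
A \emph{$j$-trial} at $x$ queries $F$ at $\Up_j(x)$ and $\Down_j(x)$.
The trial is \emph{changing} if one of the two values differs from $F(x)$.
It is \emph{violating} if one of the two points forms a violated pair with $x$.

Let $J\ge0$ be the least integer with $2dp_JW\le1/4$.
Then $R2^J=O(I)$.
Let $j_0=\lceil\log(C/\eps)\rceil$ for a large constant $C$, and let $\gamma_j=\min\{1,2^{(j_0-j)/2}\}$.
The tester rejects as soon as a trial is violating.

\[
\fbox{\parbox{.9\textwidth}{
\begin{enumerate}
\item For $j=0,\dots,J$, repeat $\Theta(R2^j)$ times:
sample $F$ and a uniformly random $x\in[k]^d$, query $F(x)$, and perform one $j$-trial at $x$.
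\item Repeat $\Theta(I/\eps)$ times:
\begin{enumerate}
\item Sample $F$ and a uniformly random $x\in[k]^d$, and query $F(x)$.
\item For $j=0,\dots,J$, perform a \emph{batch} of $N_j=\lceil100\gamma_j2^j\rceil$ independent $j$-trials at $x$.
If fewer than $N_j/8$ of them are changing, abandon $x$.
\end{enumerate}
\item Accept.
Also stop and accept if the number of queries ever exceeds a large constant multiple of $\frac I\eps\log\frac2\eps$.
\end{enumerate}
}}
\]

Step 1 makes $O(I)$ queries.
Let $f$ be $\eps$-far from monotone.
Let $\nu_j$ be the probability that a $j$-trial is violating, for random $F$ and $x$.
If $\nu_j>2^{-j}/R$ for some $j\le J$, then Step 1 rejects with probability at least $2/3$.
So assume that $\nu_j\le2^{-j}/R$ for all $j\le J$.
For a fixed $F$, let $q_j(x)$ be the probability that a $j$-trial at $x$ is changing.

\begin{clm}\label{clm:changing}
For all $j\le J$, we have $\E_{F,x}q_j(x)=O(2^{-j})$.
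\end{clm}

\begin{proof}
For uniform $x$, the coordinates of $\Up_j(x)$ are independent.
Each has density $1+p_j\psi$ with respect to the uniform distribution, where
\[
\psi(a)=\sum_s s^4\bigl(\mathbf 1[a\ge k-h_s]-\mathbf 1[a<h_s]\bigr),
\qquad\text{so}\quad
\|\psi\|_2\le\sum_s s^42^{(1-s)/2}=O(1).
\]
The squared Hellinger distance is subadditive over independent coordinates.
So $\Up_j(x)$ is within total variation distance $O(p_j\sqrt d)$ of uniform.
Hence, $\Delta=F(\Up_j(x))-F(x)$ satisfies $\E\Delta=O(Rp_j\sqrt d)=O(2^{-j})$.
Since $\Delta$ is an integer with $|\Delta|\le R$,
\[
\Pr[\Delta\ne0]\le\E|\Delta|\le\E\Delta+2R\nu_j=O(2^{-j}).
\]
The same argument applies to $\Down_j$.
\end{proof}

By Markov's inequality, batch $j\ge1$ is reached with probability at most $8\E q_{j-1}=O(2^{-j})$.
So one iteration of Step 2 makes $O(\sum_j\gamma_j)=O(\log\frac2\eps)$ queries in expectation.
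The limit is thus exceeded with probability at most $1/6$.
It remains to show that one iteration rejects with probability $\Omega(\eps/I)$.

For a fixed $F$, the \emph{level} $j(x)$ of $x$ is the least $j$ with $q_j(x)\le1/4$.
It is at most $J$, because $q_J(x)\le2dp_JW$.
By Claim~\ref{clm:changing} and Markov's inequality,
\begin{equation}\label{eqn:levels}
\Pr_{F,x}[j(x)\ge j]=O(2^{-j}).
\end{equation}
Assign each violated edge to an endpoint of the larger level, breaking ties arbitrarily.
Let $D(x)$ be as in Lemma~\ref{lem:iso}.

\begin{clm}\label{clm:success}
Given $F$ and $x$, Step 2(b) rejects with probability $\Omega\bigl(\min\{1,\gamma_{j(x)}D(x)/I\}\bigr)$.
\end{clm}

\begin{proof}
Let $D_j$ be the weight of the edges assigned to $x$ whose other endpoint has level $j$.
Then $D(x)=\sum_{j\le j(x)}D_j$.
Fix $j$.
By symmetry, we may assume that edges of total weight at least $D_j/2$ among these go up from $x$.

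Let $x<y$ be one of them, in direction $i$ and of scale $s$.
Conditioned on coordinate $i$ choosing scale $s$, the point $\Up_j(x)$ is distributed as $\Up_j(y)$ conditioned on coordinate $i$ choosing no scale.
As $q_j(y)\le1/4$, its value differs from $F(y)$ with conditional probability at most $\frac14/\frac34=\frac13$.
So, with probability at least $\frac23p_js^4$, this choice is made and the trial is violating.

The choices corresponding to two different edges are either independent or mutually exclusive.
Take a set of these edges with $\sum p_js^4=V\le1/2$.
By inclusion-exclusion, the trial is violating with probability at least $\frac23V-\frac12V^2\ge V/3$.
Each edge contributes at most $1/4$ to $V$, so we can achieve $V\ge\min\{1/4,p_jD_j/2\}$.
Hence, batch $j$ contains a violating trial with probability
\[
v_j=\Omega(\min\{1,N_jp_jD_j\})=\Omega(\min\{1,\gamma_jD_j/I\}).
\]

For $j<j(x)$, we have $q_j(x)>1/4$.
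By the Chernoff bound, $x$ is abandoned after batch $j$ with probability at most $e^{-N_j/32}$.
As $N_j\ge100\cdot2^{j/2}$, these bounds sum to less than $1/4$.
Thus, if $j\le j(x)$ and $v_0+\dots+v_{j-1}<1/4$, then batch $j$ is reached, with no earlier rejection, with probability at least $1/2$.
The rejection probability is therefore at least $\frac12\min\{\frac14,\sum_{j\le j(x)}v_j\}$.
The claim follows because $\gamma_j$ is non-increasing.
\end{proof}

Write $\gamma=\gamma_{j(x)}$ and $D=D(x)$.
We have $\sqrt D\le\sqrt{2dW}\le I$.
If $D\ge\gamma^{-2}$, then $\gamma D\ge\sqrt D$, and so $\min\{1,\gamma D/I\}\ge\sqrt D/I$.
If $0<D<\gamma^{-2}$, then $j(x)>j_0$, because $D$ is an integer.
By~\eqref{eqn:levels}, the latter points contribute at most
\[
\sum_{j>j_0}O(2^{-j})\,2^{(j-j_0)/2}=O(\eps/C)
\]
to $\E_{F,x}\sqrt D$.
By Lemmata~\ref{lem:domain} and~\ref{lem:iso}, $\E_{F,x}\sqrt D=\Omega(\eps)$.
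If $C$ is large enough, Claim~\ref{clm:success} now shows that one iteration rejects with probability $\Omega(\eps/I)$.
So one of the $\Theta(I/\eps)$ iterations rejects with probability at least $5/6$, which proves Theorem~\ref{thm:small}.

\end{document}
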